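\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand\bA{\mathbb{A}}
\newcommand\bF{\mathbb{F}}
\newcommand\bL{\mathbb{L}}
\newcommand\bS{\mathbb{S}}
\newcommand\Q{\mathbb{Q}}
\newcommand\cC{\mathcal{C}}
\newcommand\cG{\mathcal{G}}
\newcommand\cO{\mathcal{O}}
\newcommand\cU{\mathcal{U}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fb{\mathfrak{b}}
\newcommand\m{\mathfrak{m}}
\newcommand\Alg{\mathrm{Alg}}
\newcommand\perf{\mathrm{perf}}
\newcommand\red{\mathrm{red}}
\newcommand\by{\times}
\newcommand\ten{\otimes}
\newcommand\Lim{\varprojlim}
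\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Spf{Spf}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Der{Der}
\DeclareMathOperator\Exal{Exal}

\begin{document}

\begin{abstract}
For moduli functors on which a prime $p$ is nilpotent, we show that representability is decided by perfect rings and valuation rings. Assume that the functor satisfies flat descent, commutes with filtered colimits of discrete rings, and has a deformation theory with almost perfect cotangent complex. It is then a geometric derived $n$-stack if and only if its restriction to perfect rings is geometric and its formal points over complete valuation rings are uniquely effective. The base ring is arbitrary, and no approximation theorem is used. Uniqueness alone yields a formal Artin stack. The analogue for seminormal rings in characteristic $0$ is false, but over G-rings of any characteristic we prove a substitute, with smooth atlases replaced by families which lift formal arcs.
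\end{abstract}

\title{Representability of derived stacks from their perfections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section*{Introduction}

There are two general ways to show that a functor $F: s\Alg_R \to \bS$, from simplicial $R$-algebras to simplicial sets, is a geometric derived stack. The first is Lurie's form of Artin's theorem (\cite{Artin}, \cite{lurie} Theorem 7.1.6), whose hypotheses Pridham reduced in \cite{pridham} to conditions on the underived part $\pi^0F$ and on tangent cohomology. Here $R$ must be a derived G-ring, and formal points must be shown to be effective over all complete local Noetherian rings. Hypotheses of both kinds are retained in later treatments such as \cite{HR} and \cite{SAG}. The second way is the theorem of To\"en and Vezzosi (\cite{hag2} Theorem C.0.9). This works over any base, but requires that $\pi^0F$ is already known to be geometric.

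In characteristic $p$, a moduli problem is often understood on perfect rings long before it is understood on all rings. Milne represented flat cohomology on the perfect site in \cite{milne}, while the statement for all schemes is proved in \cite{BO}. Affine Deligne--Lusztig varieties in mixed characteristic are constructed as perfect schemes in \cite{zhu} and \cite{BS}. Prismatic $F$-gauges are elementary over perfect rings, and their moduli are shown to be algebraic in \cite{GM} by a long d\'evissage. The aim of this paper is a general theorem for passing from perfect rings to all rings.

We call $F$ admissible if it satisfies the standard conditions on truncation, flat descent, filtered colimits and deformation theory (Definition \ref{admdef}). No effectivity or representability is included in this. Our main result, Theorem \ref{main}, concerns admissible functors over an arbitrary simplicial ring $R$, for which $F(A)$ is empty unless $p$ is nilpotent in $\pi_0A$. It says that $F$ is a geometric derived $n$-stack if and only if its restriction to perfect rings is geometric, and the map
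\[
F(V) \to \Lim_j F(V/\pi^j)
\]
is an equivalence for all complete rank $1$ valuation rings $V$ with algebraically closed fraction field. If $\pi_0R$ is Noetherian, discrete valuation rings can be used instead, still with no excellence hypothesis. Thus the underived part in the theorem of To\"en and Vezzosi can be replaced by its perfection, at the cost of effectivity in dimension $1$. In particular, geometricity descends along $R \to R_{\perf}$ (Corollary \ref{basedescent}).

The theorem also covers functors which are not effective. If the perfection is geometric, then $\pi^0F$ is a formal Artin stack precisely when the maps above are fully faithful. By comparison, the general criterion of Emerton and Gee (\cite{EG} Theorem 1.1.1) assumes a G-ring base, a representable diagonal, and effective versal rings for the substack being constructed. Their criterion starts from a proper cover instead of from the perfection, so neither result contains the other.

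The proof constructs an atlas directly. A family $\Spec B \to F$ which is smooth after perfection need not be flat. Proposition \ref{hull} thickens it to a formally smooth map $\Spf P \to F$. This extends Schlessinger's hulls (\cite{Sch}) to families, and is a smooth counterpart of the formally \'etale charts in \cite{SAG} \S 18.2.5. We then remove the unwanted formal directions using exactly the expected number of equations, which forces flatness (Propositions \ref{sliceexists} and \ref{sliceflat}). To\"en's theorem on flat atlases (\cite{toen}) completes the argument. The difficulty is in finding the equations. They come from Proposition \ref{finitedescent}, which shows that effectivity up to Frobenius descends along finite extensions. The use of Frobenius to descend functions has a precedent in Koll\'ar's construction of finite quotients (\cite{kollar}).

Characteristic $p$ is essential: Example \ref{cusp} shows that the corresponding statement for seminormal $\Q$-algebras fails. For a G-ring of any characteristic, Theorem \ref{arcs} gives a substitute. It adds a gluing axiom, and replaces effectivity with the existence of a family, locally of finite type, through which formal arcs lift.

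The paper is arranged as follows.

Section \ref{stackssn} fixes conventions, and collects the facts we need about perfect stacks and valuation rings. Section \ref{chartsn} constructs hulls along a family, in any characteristic.

Section \ref{frobsn} studies effectivity up to Frobenius, and Section \ref{repsn} uses it to prove Theorem \ref{main}.

Section \ref{arcsn} proves Theorem \ref{arcs}, and ends with examples showing the need for the valuative, descent and gluing hypotheses.

\section{Stacks and their perfections}\label{stackssn}

Limits and fibre products of spaces are homotopy limits. A map of spaces is fully faithful if it is an equivalence onto a union of components. Complexes are graded homologically, and $M[1]$ denotes the module $M$ placed in degree $1$. Complete rings and modules are separated.

A geometric stack, without the word ``derived'', is a functor on discrete rings which is geometric for the \'etale topology and smooth morphisms (\cite{hag2} \S 2.1). Fibre products of these are underived, and no quasi-compactness or separation is assumed. As in \cite{pridham}, an $n$-stack is an $n$-truncated stack, and $\pi^0F$ is the restriction of $F$ to discrete rings. A geometric $n$-stack is $(n+2)$-geometric (\cite{pridham} Remark 1.2), so we do not keep track of the level of geometricity.

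\subsection{Background}

\begin{definition}\label{admdef}
Let $R$ be a simplicial ring and $n \ge -2$. A homotopy-preserving functor $F: s\Alg_R \to \bS$ is \emph{admissible} if it satisfies the following conditions.
\begin{enumerate}
\item $F(A)$ is $n$-truncated for all discrete $A$.
\item $F$ is homotopy-homogeneous: $F(A\by_BC) \simeq F(A)\by_{F(B)}F(C)$ whenever $A \to B$ is a square-zero extension.
\item $F$ is nilcomplete: $F(A)$ is the limit of the values of $F$ on the Postnikov tower of $A$.
\item $F$ has an almost perfect cotangent complex $\bL_{F/R}$.
\item $\pi^0F$ is an fppf sheaf, and preserves filtered colimits.
\end{enumerate}
\end{definition}

Every geometric derived $n$-stack almost of finite presentation is admissible (\cite{lurie}, \cite{pridham}, \cite{toen}). We use the following known results.

\begin{theorem}\label{known}
Let $F$ be admissible, and set $X=\pi^0F$.
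\begin{enumerate}
\item Assume that $X$ has geometric diagonal, and that there is a scheme $Z$ with a map $Z \to X$ which is flat, locally of finite presentation and surjective on algebraically closed fields. Then $X$ is geometric.
\item If $X$ is geometric, then $F$ is a geometric derived $n$-stack, almost of finite presentation.
\item If $R$ is a derived G-ring, then $F$ is geometric if and only if $X(A) \simeq \Lim_j X(A/\m^j)$ for all complete local Noetherian $\pi_0R$-algebras $A$.
\end{enumerate}
\end{theorem}
\begin{proof}
Part (1) is \cite{toen} Th\'eor\`eme 2.1. For (2), $F$ is a hypersheaf by \cite{pridham} Proposition 1.32, geometric by \cite{hag2} Theorem C.0.9, and almost of finite presentation by \cite{pridham} Theorem 1.23. Part (3) is \cite{lurie} Theorem 7.1.6.
\end{proof}

\begin{definition}\label{formaldef}
A truncated fppf sheaf $X$ on $\pi_0R$-algebras is a \emph{formal Artin stack} if it has geometric diagonal, and there is a jointly surjective family of maps $\Spf C \to X$ which are representable by geometric stacks, flat and locally of finite presentation. Here each $C$ is complete for a finitely generated ideal $I$, with $C/I$ finitely presented over $\pi_0R$.
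\end{definition}

This follows \cite{emerton}, except that the covers are flat instead of smooth, and their sources are required to be adic.

\subsection{Perfect stacks}

Fix a prime $p$; the letter $q$ always denotes a power of $p$. For an $\bF_p$-algebra $C$, write $C^{1/q}$ for the ring $C$, made into a $C$-algebra by the $q$th power map. Thus $C_{\perf}=\varinjlim_q C^{1/q}$. Say that $F$ is \emph{$p$-adic} if $F(A)$ is empty unless $p$ is nilpotent in $\pi_0A$.

\begin{definition}\label{psdef}
Let $Y \to S$ be the perfection of a finitely presented map of affine $\bF_p$-schemes. It is \emph{perfectly smooth} if $Y$ is covered by the images of $S$-schemes $W$ admitting \'etale $S$-morphisms
\[
Y \by \bA^m_{\perf} \longleftarrow W \longrightarrow S \by \bA^e_{\perf},
\]
where $m$ and $e$ may depend on $W$.
\end{definition}

This class is stable under base change and composition. It is also local on the source. Indeed, if $Y' \to Y$ and $Y' \to S$ are perfectly smooth, then the fibre product over $Y'$ of schemes $W$ for the two maps is \'etale over some $Y \by \bA^a_{\perf}$ and over some $S \by \bA^b_{\perf}$.

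\begin{definition}
For a functor $X$ on $\pi_0R$-algebras, let $X_{\perf}$ be its restriction to perfect $\pi_0R/p$-algebras. Say that $X_{\perf}$ is \emph{geometric} if it is a geometric stack for the \'etale topology and perfectly smooth morphisms, with an atlas consisting of perfections of finitely presented affine $\pi_0R/p$-schemes.
\end{definition}

These stacks are closed under base change and fibre products. Perfection sends geometric stacks locally of finite presentation to geometric perfect stacks, and smooth maps to perfectly smooth maps. In the appendices to \cite{zhu} and \cite{XZ}, perfect smoothness is defined with $m=0$. Allowing $m>0$ only weakens the hypothesis of Theorem \ref{main}.

\subsection{Henselian and analytic points}

\begin{lemma}\label{hensel}
Let $C \to C'$ be a surjection of strictly henselian local rings, and $\cG$ a geometric stack over $C$.
\begin{enumerate}
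\item If $\cG$ is smooth over $C$, then $\cG(C) \to \cG(C')$ is surjective on $\pi_0$.
\item If $pC=0$ and $\cG_{\perf}$ is perfectly smooth over $C_{\perf}$, then $\cG(C_{\perf}) \to \cG(C'_{\perf})$ is surjective on $\pi_0$.
\item If $C$ is $I$-adically complete, then $\cG(C) \simeq \Lim_j \cG(C/I^j)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Points over a strictly henselian ring lift to an atlas, so in (1) and (2) we may assume that the stack is an affine scheme $Y$. Then (1) is Hensel's lemma.

For (2), choose $W$ as in Definition \ref{psdef}, with image containing the closed point. Its pullback to $C'_{\perf}$ is \'etale over a perfect affine space and has non-empty closed fibre. The residue field is algebraically closed, so this pullback has a section. The resulting point of $W(C'_{\perf})$ lifts to $W(C_{\perf})$, since $W$ is \'etale over a perfect affine space over $C_{\perf}$.

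Part (3) is clear for affine schemes. In general, (1) lifts any point of the limit to an atlas, one step at a time, which gives surjectivity on $\pi_0$. Full faithfulness follows by induction, applied to the diagonal.
\end{proof}

\begin{definition}
A \emph{test ring} is a complete rank $1$ valuation ring $V$ with algebraically closed fraction field. For any complete rank $1$ valuation ring $V$, set $\hat{X}(V):=\Lim_j X(V/\pi^j)$, where $\pi$ is a non-zero non-unit.

If $C$ is complete for a finitely generated ideal $I$, an \emph{analytic point} of $C$ is a homomorphism to a test ring $V$ with $0 \ne IV \ne V$. Such a map is automatically continuous.
\end{definition}

\begin{lemma}\label{analytic}
For $C$ and $I$ as above, an ideal $\fa \subset C$ contains a power of $I$ if and only if no analytic point kills $\fa$. If $C$ is Noetherian, it suffices to consider analytic points which factor through a complete discrete valuation ring with algebraically closed residue field.
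\end{lemma}
\begin{proof}
One direction is clear. Suppose that the image $\bar{I}$ of $I$ in $C/\fa$ is not nilpotent. It lies in the Jacobson radical, so Nakayama's lemma gives $\bar{I}^j \ne \bar{I}^{j+1}$ for all $j$. The blow-up of $\bar{I}$ therefore has non-empty exceptional divisor. Dividing a local ring at a point of this divisor by a minimal prime, we obtain a local domain in which $I$ generates $(\pi)$, for a non-zero non-unit $\pi$.

Choose a valuation ring dominating this domain, which can be taken discrete in the Noetherian case. Divide by $\bigcap_j (\pi^j)$ and localise at the radical of $(\pi)$. This gives a rank $1$ valuation ring, which we then extend and complete.
\end{proof}

\section{Formal charts}\label{chartsn}

In this section, $R$ is discrete, $F$ is admissible and $X=\pi^0F$.

\subsection{Hulls along a family}

Given $\xi \in X(A)$, let $\bL_{A/F}$ be the cone of $\xi^*\bL_{F/R} \to \bL_{A/R}$. An \emph{$F$-extension} of $A$ by a module $M$ is a square-zero extension $A' \to A$ with kernel $M$, together with a lift of $\xi$ to $X(A')$. By homogeneity, $F$-extensions are classified by $\Ext^1_A(\bL_{A/F},M)$. The class of $A'$ is the composite $\bL_{A/F} \to \bL_{A/A'} \to M[1]$.

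\begin{proposition}\label{hull}
Take a finitely presented $R$-algebra $B$ and $\xi \in X(B)$. There is an $R$-algebra $P$, complete for a finitely generated ideal $I$ with $P/I=B$, and a map $\hat{\xi}: \Spf P \to X$ extending $\xi$, with the following properties.
\begin{enumerate}
\item $\hat{\xi}$ is formally smooth: for all nilpotent surjections $A' \to A$, the map
\[
(\Spf P)(A') \to (\Spf P)(A)\by_{X(A)}X(A')
\]
is surjective on $\pi_0$.
\item There is an integer $\delta$ such that, at every field-valued point, the homotopy groups of the relative tangent space of $\hat{\xi}$ are finite-dimensional with Euler characteristic $\delta$.
\end{enumerate}
\end{proposition}
\begin{proof}
Represent $\bL_{B/F}$ by a bounded below complex of free modules, finitely generated in degrees $\le 1$. Let $E$ be the subcomplex in degrees $\le 0$, and $\delta$ its Euler characteristic. Call a complex positive if its homology lies in degrees $\ge 1$. Every map from $E$ to a positive complex is null-homotopic.

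Starting from $P_0=B$, we construct $F$-extensions $P_{j+1} \to P_j$ and exact triangles
\[
E \to L_j \to N_j, \qquad L_j:=\bL_{P_j/F}\ten^{\mathbf{L}}_{P_j}B,
\]
with $N_j$ positive. Given the $j$th triangle, set $M_j:=\mathrm{H}_1N_j$, and let $P_{j+1}$ be the $F$-extension classified by $L_j \to N_j \to M_j[1]$. The cone of $L_{j+1} \to L_j$ is the positive complex $\Lambda:=\bL_{P_j/P_{j+1}}\ten^{\mathbf{L}}B$. It has $\mathrm{H}_1\Lambda=M_j$, and the classifying map is also the composite $L_j \to \Lambda \to M_j[1]$.

We wish to extend $L_j \to \Lambda$ to a map $N_j \to \Lambda$ over $M_j[1]$. The obstruction is a map from $E$ to the fibre of $\Lambda \to M_j[1]$, so it vanishes. Let $N_{j+1}$ be the fibre of such an extension. Since $N_j \to \Lambda$ is an isomorphism on $\mathrm{H}_1$, the complex $N_{j+1}$ is positive and $M_{j+1} \to M_j$ is zero. We obtain a triangle $E \to L_{j+1} \to N_{j+1}$, mapping to its predecessor by the identity on $E$.

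For any $B$-module $M$, we have $\Ext^1(E,M)=0$, so $\Hom(M_j,M) \to \Ext^1(L_j,M)$ is surjective. In other words,
\begin{itemize}
\item[$(\dagger)$] every $F$-extension of $P_j$ by a $B$-module receives a map of $F$-extensions from $P_{j+1}$.
\end{itemize}

We next show that the tower is adic. Write $I_j:=\ker(P_j \to B)$, so $I_j^{j+1}=0$. The cone of $N_j \to N_0$ is $\bL_{B/P_j}$, so for $j \ge 1$ we have
\[
I_j/I_j^2=\mathrm{coker}(M_j \to M_0)=M_0.
\]
Thus $P_j/I_j^2=P_1$. Now set $A:=P_{j+1}/I_{j+1}^{j+1}$, for $j \ge 1$. Applying $(\dagger)$ along the adic filtration of $A$, we lift the identity of $P_1$ to a map $P_j \to A$, which is necessarily surjective. The composite $P_j \to A \to P_j$ is the identity on $P_1$, hence on the associated graded ring, so it is bijective. Therefore $A=P_j$.

Let $P:=\Lim P_j$, and let $I$ be generated by lifts of finitely many generators of $M_0$. By \cite{stacks} Tag 09B8, $P$ is $I$-adically complete with $P/I^{j+1}=P_j$.

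For (1), we may assume that the kernel $M$ of $A' \to A$ is square-zero. Filtering it by the submodules $I^iM$, we may assume that it is a $B$-module. We then pull the extension back to some $P_j$, and apply $(\dagger)$.

For (2), the homotopy groups at a $k$-valued point are $\Ext^{-i}(L_1,k)$, for $i \ge 0$. The connecting map $\Ext^0(E,k) \to \Hom(M_1,k)$ factors through $\Hom(M_0,k)$, so it is zero. Hence $\Ext^{-i}(L_1,k)=\Ext^{-i}(E,k)$ for all $i \ge 0$.
\end{proof}

We call $P$ a \emph{hull} of $\xi$. An ind-\'etale $B$-algebra $B'$ lifts uniquely to each $P_j$. The limit of these lifts again satisfies (1) and (2), and we refer to it as the base change of $P$ to $B'$.

\subsection{Charts for the fibres}

\begin{lemma}\label{charts}
Assume that $X$ has geometric diagonal. Take an affine scheme $T$ over $X$, and a smooth map $W_0 \to \Spec B\by_XT$ of relative dimension $\rho$, with $W_0$ affine. Then there is an $I$-adically complete $P$-algebra $\cO(W)$, with compatible smooth maps
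\[
W_j:=\Spec \cO(W)/I^{j+1} \to \Spec P_j\by_XT
\]
extending the given one. The formal scheme $W=\Spf \cO(W)$ is formally smooth over $T$, and at every field-valued point of $W_0$ we have
\[
\dim_k \Der_{\cO(T)}(\cO(W),k)=\delta+\rho.
\]
\end{lemma}
\begin{proof}
Set $\cG_j:=\Spec P_j\by_XT$. Given $W_j$, let $M$ be the pullback to $W_j$ of the ideal of $\cG_j$ in $\cG_{j+1}$. Since $W_j$ is affine and smooth over $\cG_j$, we have $\Ext^2(\bL_{W_j/\cG_j},M)=0$. The canonical map $\bL_{\cG_j/\cG_{j+1}}|_{W_j} \to M[1]$ therefore extends to $\bL_{W_j/\cG_{j+1}}$. This defines a square-zero thickening $W_{j+1} \to \cG_{j+1}$ with ideal $M$. It is flat by the local criterion, and hence smooth. Take $\cO(W):=\Lim \cO(W_j)$.

Formal smoothness follows from Proposition \ref{hull}(1). For the last statement, the relative tangent spaces of $W \to \Spf P\by_XT \to T$ form a fibre sequence. Its second map is surjective on $\pi_0$ by smoothness, so Euler characteristics add.
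\end{proof}

\section{Effectivity up to Frobenius}\label{frobsn}

In this section, $R$ is discrete and $F$ is admissible and $p$-adic. We assume that $X=\pi^0F$ has geometric diagonal, and that $X_{\perf}$ is geometric.

\subsection{Local coordinates}

The perfection of a finitely presented $R/p$-algebra is a filtered colimit of finitely presented algebras with the same perfection. Since $X$ preserves filtered colimits, an atlas for $X_{\perf}$ thus comes from a family of maps $U \to X$, with $U$ affine and finitely presented over $R/p$. As $F$ is $p$-adic, these maps are jointly surjective on algebraically closed fields. Fix one of them.

\begin{lemma}\label{coords}
Every point of $U$ has an \'etale neighbourhood $\Spec B \to U$ carrying the following data:
\begin{enumerate}
\item an affine scheme $Y_0$, a smooth map $Y_0 \to \Spec B\by_XU$ of constant relative dimension $r$, and a lift $\sigma: \Spec B \to Y_0$ of the graph of $\Spec B \to U$;
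\item functions $s=(s_1,\ldots,s_e)$ on $Y_0$, with $\sigma^*s=0$ and with zero set the image of $\sigma$, such that $s: Y_0 \to \bA^e_B$ is \'etale on perfections;
\item for variables $w=(w_1,\ldots,w_e)$ and some $q$, a $B$-algebra map
\[
\phi_0: \cO(Y_0) \to B[[w]]^{1/q},
\]
which sends $s$ to the image of $w \in B[[w]]$, and whose composite with $B[[w]]^{1/q} \to B^{1/q}$ is induced by $\sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a smooth affine chart $Y' \to U\by_XU$, of constant relative dimension, whose image contains the given point of the diagonal. The first projection $Y' \to U$ is perfectly smooth on perfections. \'Etale schemes are unchanged by perfection, so we may replace $Y'$ by an \'etale scheme over some $Y'\by\bA^m$, and assume that $Y'_{\perf}$ is \'etale over $U_{\perf}\by\bA^e_{\perf}$. After raising the $e$ coordinates to a power of $p$, they come from functions $s$ on $Y'$.

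By smoothness, the diagonal lifts to $Y'$ over an \'etale neighbourhood $\Spec B$. This gives a section $\sigma$ of $Y_0:=\Spec B\by_UY'$. Replace $s$ by $s-\sigma^*s$. The image of $\sigma$ is then open and closed in the zero set of $s$, and we remove the rest of that set by inverting a function on $Y_0$.

Finally, $B[[w]]_{\perf} \to B_{\perf}$ is a henselian surjection, and $\cO(Y_0)_{\perf}$ is \'etale over $B[w]_{\perf}$. Hence $\sigma$ lifts to a map $\cO(Y_0) \to B[[w]]_{\perf}$ sending $s$ to $w$. This gives $\phi_0$, because $Y_0$ is finitely presented over $B$.
\end{proof}

Let $(P,I,\hat{\xi})$ be a hull of $\Spec B \to X$, and extend $Y_0$ to a formal scheme $Y$ by Lemma \ref{charts}, with $T=U$. Thus $\cO(Y)$ is both a $P$-algebra and an $\cO(U)$-algebra. All these data can be base changed to an ind-\'etale $B$-algebra, and we keep the same notation when we do so.

\begin{definition}
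Let $\cC$ be the category of $P/p$-algebras which are $I$-adically complete, local and strictly henselian. For $C \in \cC$, say that $\hat{\xi}$ is \emph{effective} on $C$ if its image in $\Lim_jX(C/I^jC)$ comes from $X(C)$. Say that it is \emph{potentially effective} on $C$ if it is effective on some $C^{1/q}$.
\end{definition}

If $C$ lies in $\cC$, then so do $C^{1/q}$, $C[[w]]$, the quotients of $C$ by proper closed ideals, and the local factors of finite free $C$-algebras. Both kinds of effectivity pass from the source to the target of a morphism in $\cC$. Applying Lemma \ref{hensel}(3) to the diagonal shows that $X(C) \to \Lim_jX(C/I^jC)$ is fully faithful.

\subsection{Lifting and gluing}

\begin{lemma}\label{lift}
Let $C \to C'$ be a surjection in $\cC$, with $\hat{\xi}$ potentially effective on $C$. After enlarging $q$, any $P$-algebra map $\cO(Y) \to C'^{1/q}$ lifts to a $P$-algebra map $\cO(Y) \to C^{1/q}$.

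Consequently, $\hat{\xi}$ is potentially effective on an object $C$ of $\cC$ if and only if there is a $P$-algebra map $\cO(Y) \to C^{1/q}$ for some $q$.
\end{lemma}
\begin{proof}
Replacing $C$ and $C'$ by roots, we may assume that $q=1$ and that $\hat{\xi}$ comes from a point of $X(C)$. Let $\cU:=\Spec C\by_XU$. The given map determines a point of $\Lim_j \cU(C'/I^j)$, and so a point of $\cU(C')$ by Lemma \ref{hensel}(3). Its image in $\cU(C'_{\perf})$ lifts to $\cU(C_{\perf})$, by Lemma \ref{hensel}(2). Since $\cU$ preserves filtered colimits, we may pass to roots again and assume that the point lifts to $\cU(C)$.

Write $C_j:=C/I^{j+1}$ and $C'_j:=C'/I^{j+1}$. Pulling $Y_j$ back along this point of $\cU$ gives compatible smooth stacks over the rings $C_j$, with compatible sections over the rings $C'_j$. Extend the sections inductively, by applying homogeneity and Lemma \ref{hensel}(1) to the surjections $C_0 \to C'_0$ and $C_{j+1} \to C_j\by_{C'_j}C'_{j+1}$. The limit is the required map $\cO(Y) \to C$.

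For the second statement, a map $\cO(Y) \to C^{1/q}$ gives a point of $U(C^{1/q})$ whose image in $X$ has completion $\hat{\xi}$. Conversely, apply the first statement to $C \to C/IC$ and the map induced by $\sigma$.
\end{proof}

The next lemma takes the place of Noetherian hypotheses.

\begin{lemma}\label{frob}
Take $C \in \cC$.
\begin{enumerate}
\item Let $\fa=\lambda(M)$, for a linear map $\lambda: C^m \to C$ and a closed submodule $M \subset C^m$. If $a$ lies in the closure $\bar{\fa}$, then $a^p \in \fa$.
\item If $\fb \subset IC$ is a closed ideal of nilpotent elements, then there is a $q$ with $b^q=0$ for all $b \in \fb$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), write $a=\sum_{j \ge 0} a_j$, with $a_j=\lambda(m_j) \in I^jC$ and $m_j \in M$. Then
\[
a^p=\sum_j a_j^p=\lambda\Big(\sum_j a_j^{p-1}m_j\Big),
\]
and the last sum converges in $M$.

For (2), $\fb$ is the union of the closed subgroups $\{b : b^q=0\}$. By the Baire category theorem, one of them contains some $\fb\cap I^jC$. Since $b^{p^j} \in \fb\cap I^jC$ for all $b \in \fb$, the result follows.
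\end{proof}

\begin{lemma}\label{glue}
Take $C \in \cC$ and proper closed ideals $\fb_1,\ldots,\fb_m$, with $\hat{\xi}$ potentially effective on each $C/\fb_i$. Then it is potentially effective on $C/\bigcap_i\fb_i$. If the closed sets $\Spec C/\fb_i$ cover $\Spec C$, then it is potentially effective on $C$.
\end{lemma}
\begin{proof}
For the first statement we may take $m=2$. Let $\fb$ be the closure of $\fb_1+\fb_2$. By Lemma \ref{lift}, there is a map $\cO(Y) \to (C/\fb_1)^{1/q}$, and after enlarging $q$ there is a map $\cO(Y) \to (C/\fb_2)^{1/q}$ agreeing with it in $(C/\fb)^{1/q}$. Apply Lemma \ref{frob}(1) to $\fb_1\oplus\fb_2 \subset C^2$. It shows that the two maps agree in $(C/(\fb_1+\fb_2))^{1/pq}$. They therefore glue to a map $\cO(Y) \to (C/\fb_1\cap\fb_2)^{1/pq}$.

For the second statement, add $IC$ to the list of ideals. Their intersection $\fb'$ then satisfies the hypotheses of Lemma \ref{frob}(2), so some $C \to C^{1/q}$ factors through $C/\fb'$.
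\end{proof}

\subsection{Finite descent}

\begin{proposition}\label{finitedescent}
Let $A \to Q$ be a finite injective map in $\cC$. If $\hat{\xi}$ is potentially effective on $Q$, then it is potentially effective on $A$.
\end{proposition}
\begin{proof}
We use the standard refinement of a finite cover by a flat cover and a closed cover. Write $Q=\tilde{A}/\fa$, where
\[
\tilde{A}=A[u_1,\ldots,u_m]/(g_1(u_1),\ldots,g_m(u_m))
\]
for monic polynomials $g_i$. The ideal $\fa$ is closed, since $Q$ is separated. Choose a local finite free $A$-algebra $A'$ over which every $g_i$ is a product of linear factors.

Each choice $\alpha$ of one factor from each $g_i$ defines an evaluation map $\tilde{A}\ten_AA' \to A'$. Let $\fa_{\alpha}$ be the image of $\fa\ten_AA'$, so that $A'/\fa_{\alpha}$ is a $Q$-algebra. The closed sets defined by the $\fa_{\alpha}$ cover $\Spec A'$, because $\Spec Q \to \Spec A$ is surjective. By Lemma \ref{frob}(1), the closures $\bar{\fa}_{\alpha}$ define the same closed sets. Discarding unit ideals and applying Lemma \ref{glue}, we find that $\hat{\xi}$ is potentially effective on $A'$.

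Since $A'^{1/q}$ is finite free over $A^{1/q}$, we may pass to roots and assume that $\hat{\xi}$ is effective on $A'$. Let $A^{\bullet}$ be the \v{C}ech nerve of $A \to A'$; its terms are finite products of objects of $\cC$. By flat descent, $X(A) \to \Lim_jX(A/I^j)$ is the total space of the levelwise fully faithful map $X(A^{\bullet}) \to \Lim_jX(A^{\bullet}/I^j)$. The point $\hat{\xi}$ lies in the image in every level, so it comes from $X(A)$.
\end{proof}

\begin{proposition}\label{locus}
Assume that $B$ is strictly henselian. There is a closed ideal $J$ of $P$, with $p \in J \subset I$, such that
\begin{enumerate}
\item $\hat{\xi}$ is potentially effective on $P/J$, and
\item $JV=0$ for every test ring $V \in \cC$ on which $\hat{\xi}$ is effective.
\end{enumerate}
\end{proposition}
\begin{proof}
Set $Q:=\Lim_j\cO(Y_j)/(p,s)$. The map $\sigma^*: Q/IQ=\cO(Y_0)/(s) \to B$ has finitely generated nilpotent kernel, so $Q/IQ$ is finite over $B$. Hence $Q$ lies in $\cC$ and is finite over $P$. Let $J:=\ker(P \to Q)$. Since $\hat{\xi}$ is effective on $Q$, Proposition \ref{finitedescent} gives (1).

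For (2), we show that $P \to V$ factors through $Q$. We may assume that $IV=\pi V \ne 0$. Apply Lemma \ref{lift} to $V[[w]] \to (V/\pi)[[w]]$ and the map induced by $\phi_0$. As $V$ is perfect, we obtain a $P$-algebra map
\[
\phi: \cO(Y) \to V[[w^{1/q}]], \qquad \phi(s) \equiv w \mod \pi^{1/q}.
\]

Consider the map $V[[t_1,\ldots,t_e]] \to V[[w^{1/q}]]$ given by $t \mapsto \phi(s)$. Modulo $\pi^{1/q}$, it is free of rank $q^e$. Both rings are $\pi$-adically complete and torsion-free, so the map is itself free of rank $q^e$. Thus $V[[w^{1/q}]]/(\phi(s))$ is a non-zero finite free $V$-algebra, and so has a $V$-valued point. This gives a $P$-algebra map $\cO(Y) \to V$ killing $p$ and $s$, as required.
\end{proof}

\section{Representability}\label{repsn}

\subsection{Slices}

We keep the hypotheses and notation of \S \ref{frobsn}. Give $P[[w]]$ the topology defined by $I':=(I,w)$, and set $D:=\delta+r$.

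\begin{definition}
An analytic point $P[[w]] \to V$ is \emph{effective} if the image of $\hat{\xi}$ in $\hat{X}(V)$ comes from $X(V)$. A \emph{slice} is a sequence $f=(f_1,\ldots,f_D)$ in $I'$ which is not killed by any effective analytic point.
\end{definition}

For an effective analytic point, $X(V)$ is non-empty, so $pV=0$. Thus $V$ lies in $\cC$, and $\hat{\xi}$ is effective on $V$ in the earlier sense.

\begin{lemma}\label{slicecrit}
If $f$ is a slice and $W$ is as in Lemma \ref{charts}, then $(f)$ contains a power of $I'$ in $\cO(W)[[w]]$. Conversely, a sequence $f_1,\ldots,f_D \in I'$ is a slice provided that
\begin{equation}\label{finiteorder}
I'^N \subset (f)+I'^{N+1} \quad\text{in } \cO(Y)[[w]]
\end{equation}
for some $N$.
\end{lemma}
\begin{proof}
An analytic point of $\cO(W)[[w]]$ gives a point of $T(V)$, and hence a point of $X(V)$ with completion $\hat{\xi}$. Its restriction to $P[[w]]$ is therefore effective, and the first statement follows from Lemma \ref{analytic}.

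Conversely, an effective analytic point of $P[[w]]$ extends to $\cO(Y)[[w]]$ by Lemma \ref{lift}, since $V$ is perfect. If it killed $f$, then (\ref{finiteorder}) would give $I'^NV=I'^{N+1}V$, which is impossible.
\end{proof}

\begin{proposition}\label{sliceexists}
After replacing $\Spec B$ by an \'etale neighbourhood of any given point, a slice exists.
\end{proposition}
\begin{proof}
By Lemma \ref{slicecrit}, being a slice is equivalent to (\ref{finiteorder}). For fixed $N$, that condition involves finitely many elements and equations modulo $I'^{N+1}$, so it spreads from a strict henselisation to an \'etale neighbourhood. We may therefore assume that $B$ is strictly henselian, with residue field $k$.

Let $K$ be the kernel of $\sigma^*: \cO(Y) \to B$. This is a finitely generated ideal containing $I$ and $s$. Since $B$ is ind-\'etale over $\cO(U)$, we have
\[
\Hom_B(K/K^2,k)=\Der_{\cO(U)}(\cO(Y),k),
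\]
which has dimension $\delta+r=D$ by Lemma \ref{charts}. Choose $y_1,\ldots,y_D$ with $K=(y)+K^2$.

Take $J$ from Proposition \ref{locus}, and set $C:=(P/J)[[w]]$. Then $\hat{\xi}$ is potentially effective on $C$, and $C/IC=B[[w]]$. By Lemma \ref{lift}, after enlarging $q$ we may lift $\phi_0$ to a $P$-algebra map
\[
\phi: \cO(Y) \to C^{1/q}.
\]
It sends $K$ into the kernel of $C^{1/q} \to B^{1/q}$, so the $q$th power of any element of $\phi(K)$ is the image of an element of $I' \subset P[[w]]$. Choose $f_i \in I'$ with image $\phi(y_i)^q$.

Suppose that an effective analytic point $z: P[[w]] \to V$ kills $f$. By Proposition \ref{locus}(2), it factors through $C$. As $V$ is perfect, it extends uniquely to $C^{1/q}$. The composite $z\phi: \cO(Y) \to V$ kills $y$, and maps $K$ into the maximal ideal. Hence $z\phi(K)V$ is a finitely generated proper ideal equal to its square, so it is zero.

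Since $I \subset K$, this gives $IV=0$. Thus $z$ factors through $B[[w]]^{1/q}$, where $\phi(s)=w$. Since $s$ lies in $K$, we also have $z(w)=0$. Therefore $I'V=0$, contradicting the assumption that $z$ is analytic.
\end{proof}

\begin{proposition}\label{sliceflat}
Assume that $B$ is \'etale over $\cO(U)$, and let $Z \subset \Spf P[[w]]$ be the zero locus of a slice $f$. Then $Z \to X$ is representable by geometric stacks, flat, and locally of finite presentation.
\end{proposition}
\begin{proof}
Take $T=\Spec A$ over $X$, and let $W_0$, $\rho$ and $W$ be as in Lemma \ref{charts}. Set $S:=\cO(W)[[w]]/(f)$. By Lemma \ref{slicecrit}, $I'$ is nilpotent in $S$, with $S/I'=\cO(W_0)$. As $W_0$ ranges over an atlas of $\Spec B\by_XT$, the schemes $\Spec S$ form a smooth atlas of $Z\by_XT$, which is therefore geometric. It remains to show that $S$ is finitely presented and flat over $A$.

The algebra $S$ is finitely generated, so choose a surjection $A[t]=A[t_1,\ldots,t_m] \to S$, with kernel $\fa$. The kernel $\fb$ of $A[t] \to \cO(W_0)$ is finitely generated, and $\fb^N \subset \fa$ for large $N$. By formal smoothness, $\cO(W)[[w]] \to S$ lifts to $A[t]/\fb^N$. This makes $S$ a retract of $(A[t]/\fb^N)/(f)$, so $S$ is finitely presented.

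Now take a point $x: S \to k$, with $k$ algebraically closed. Write $h^0$ for the dimension of $\Der_A(S,k)$, and $h^1$ for that of the space $\Exal_A(S,k)$ of square-zero extensions. By formal smoothness, every such extension receives a map from $\cO(W)[[w]]$. We thus have an exact sequence
\begin{align*}
0 \to \Der_A(S,k) &\to \Der_A(\cO(W)[[w]],k)\\
&\to \Hom_S((f)/(f)^2,k) \to \Exal_A(S,k) \to 0,
\end{align*}
and so
\[
h^0-h^1 \ge (\delta+\rho+e)-D=e-r+\rho.
\]

We claim that the right-hand side is the dimension $d$ at $x$ of the fibre of $\Spec S \to T$. That fibre is a nilpotent thickening of the fibre of $W_0$, which is smooth of relative dimension $\rho$ over $\Spec k\by_XU$. Let $b$ be the image of $x$ in $\Spec B$. The point $x$ identifies the images in $X(k)$ of $b$ and of the point of $T$. Under this identification, $x$ and $\sigma(b)$ have the same image in $\Spec k\by_XU$. The fibre of $Y_0$ over $b$ has dimension $e$ at $\sigma(b)$, and is smooth of relative dimension $r$ over $\Spec k\by_XU$. Hence $d=e-r+\rho$.

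The presentation $S=A[t]/\fa$ now gives
\[
\dim_k(\fa\ten_{A[t]}k)=m-h^0+h^1 \le m-d.
\]
Thus $\fa$ is generated near $x$ by $m-d$ elements. So $S$ is a relative global complete intersection near $x$, and hence flat (\cite{stacks} Tags 00ST and 00SW).
\end{proof}

\subsection{A perfect representability theorem}

\begin{theorem}\label{main}
Let $R$ be any simplicial ring, and $F: s\Alg_R \to \bS$ an admissible $p$-adic functor, with $X=\pi^0F$. Then $F$ is a geometric derived $n$-stack, almost of finite presentation, if and only if the following conditions hold.
\begin{enumerate}
\item $X_{\perf}$ is geometric.
\item For all test rings $V$ over $\pi_0R$, the map $X(V) \to \hat{X}(V)$ is fully faithful.
\item For all test rings $V$ over $\pi_0R$, the map $X(V) \to \hat{X}(V)$ is surjective on $\pi_0$.
\end{enumerate}
Moreover, if (1) holds, then $X$ is a formal Artin stack if and only if (2) holds.

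When $\pi_0R$ is Noetherian, both statements remain true with test rings replaced by complete discrete valuation rings with algebraically closed residue field.
\end{theorem}
\begin{proof}
If $F$ is geometric, then so is $X_{\perf}$. The other necessity statements follow from Lemma \ref{hensel}(3), applied to $X$ or to its diagonal.

For sufficiency, Theorem \ref{known}(2) reduces everything to statements about $X$. We may therefore replace $R$ by $\pi_0R$. We argue by induction on $n$, over all base rings at once. When $n=-2$, we have $X=\Spec R$ and there is nothing to prove.

Assume (1) and (2). Take a finitely presented $R$-algebra $A$ and points $x,y \in X(A)$. Let $G$ be the functor on $s\Alg_A$ of paths from $x$ to $y$. It is $p$-adic, and admissible with $n-1$ in place of $n$. It satisfies (1), since geometric perfect stacks are closed under fibre products. It satisfies (2) and (3), because $F$ satisfies (2). By induction, $\pi^0G$ is geometric. Since $X$ preserves filtered colimits, it follows that $X$ has geometric diagonal.

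The results of \S \ref{frobsn} are now available. By Proposition \ref{sliceexists}, each $U$ has an \'etale cover by schemes $\Spec B$ admitting slices. By Proposition \ref{sliceflat}, the resulting maps $Z \to X$ are representable, flat and locally of finite presentation. They are jointly surjective, because $Z$ contains $\Spec B$. Thus $X$ is a formal Artin stack.

If (3) also holds, then every analytic point of $P[[w]]$ is effective, so none kills the slice $f$. By Lemma \ref{analytic}, $(f)$ contains a power of $I'$. Each $Z$ is therefore an affine scheme, and $X$ is geometric by Theorem \ref{known}(1).

When $R$ is Noetherian, so are $A$ and $P[[w]]$. The same induction then works with discrete valuation rings, by the second part of Lemma \ref{analytic}.
\end{proof}

\begin{remark}
Suppose that (1) and (2) hold, but that (3) is known only for test rings of characteristic $p$. Applying the theorem over $\pi_0R/p^m$ shows that the restriction of $F$ to this ring is geometric, for every $m$. Thus only rings of characteristic $p$ enter into conditions (1)--(3) for $p$-adic formal stacks.
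\end{remark}

\begin{corollary}\label{basedescent}
Let $R \to R'$ be a map of $\bF_p$-algebras inducing an isomorphism on perfections, such as $R \to R_{\red}$ or $R \to R_{\perf}$. An admissible functor on $s\Alg_R$ is geometric if and only if its restriction to $s\Alg_{R'}$ is geometric.
\end{corollary}
\begin{proof}
The rings $R$ and $R'$ have the same perfect algebras, and hence the same test rings. They also have the same perfections of finitely presented algebras, since defining equations can be raised to a power of $p$. The conditions of Theorem \ref{main} therefore agree for the two functors.
\end{proof}

\section{Arbitrary characteristic}\label{arcsn}

\subsection{Lifting arcs}

Without Frobenius, Lemma \ref{glue} has to be imposed as an axiom. Over a G-ring, this allows us to work with much weaker covers.

\begin{theorem}\label{arcs}
Let $R$ be a derived G-ring, and $F: s\Alg_R \to \bS$ an admissible functor for which $X=\pi^0F$ has geometric diagonal. Then $F$ is a geometric derived $n$-stack if and only if the following conditions hold.
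\begin{enumerate}
\item For all surjections $A_1 \to A_0 \leftarrow A_2$ of complete local Noetherian $\pi_0R$-algebras,
\[
X(A_1\by_{A_0}A_2) \simeq X(A_1)\by_{X(A_0)}X(A_2).
\]
\item There is a scheme $U$, locally of finite type over $\pi_0R$, and a map $U \to X$ which is surjective on algebraically closed fields and has the following property. For every complete discrete valuation ring $V$ with algebraically closed residue field $k$, each point of
\[
U(k)\by_{X(k)}\hat{X}(V)
\]
comes from $U(V)$ after a finite extension of $V$.
\end{enumerate}
\end{theorem}
\begin{proof}
If $F$ is geometric, then (1) holds by cohesiveness (\cite{lurie} Proposition 5.3.7), and any smooth atlas satisfies (2).

For the converse, we use Theorem \ref{known}(3). Take a complete local Noetherian $\pi_0R$-algebra $(A,\m)$, and write $\hat{X}(C):=\Lim_jX(C/\m^jC)$ for finite $A$-algebras $C$. Applying Theorem \ref{known} to the diagonal shows that $X(C) \to \hat{X}(C)$ is fully faithful. Given $\hat{x} \in \hat{X}(A)$, we must show that it is effective, meaning that it comes from $X(A)$.

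We first show that effectivity of $\hat{x}$ descends along finite maps $A \to Q$ which are surjective on spectra. By the construction in Proposition \ref{finitedescent}, it suffices to treat finite free covers, unions of two closed subschemes, and square-zero extensions. The first case is dealt with exactly as in that proof.

For a union of closed subschemes, write $C=C_1\by_{C_0}C_2$, with $C$ local. The Artin--Rees lemma identifies the pro-systems $\{C/\m^j\}$ and $\{C_1/\m^j\by_{C_0/\m^j}C_2/\m^j\}$. By homogeneity, $\hat{X}$ therefore preserves this fibre product. So does $X$, by (1). Full faithfulness over $C_0$ now shows that effectivity on $C_1$ and $C_2$ implies effectivity on $C$.

For a square-zero extension $C' \to C$ with kernel $M$, suppose that $\hat{x}$ comes from $x \in X(C)$. The lifts of $x$ to $X(C')$ are the null-homotopies of a map $x^*\bL_{F/R} \to M[1]$. The same description holds modulo $\m^j$, with $M$ replaced by its image $M_j$ in $C'/\m^j$. Since $M$ is the homotopy limit of the $M_j$, every formal lift comes from a lift of $x$.

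It remains to find $Q$. Take a non-empty smooth affine chart $Y_0$ of $\Spec(A/\m)\by_XU$. As in Lemma \ref{charts}, extend it to a smooth formal chart $Y$ of $\Spf A\by_XU$. Choose a closed point $y \in Y_0$, and let $s_1,\ldots,s_e \in \hat{\cO}_{Y,y}$ lift a system of parameters of $\hat{\cO}_{Y_0,y}$. Then $Q:=\hat{\cO}_{Y,y}/(s)$ is finite over $A$. The map $\Spec Q \to U$ shows that $\hat{x}$ is effective on $Q$.

Suppose that $\Spec Q \to \Spec A$ is not surjective. Its image is closed and contains $\m$, so it misses a prime of dimension $1$. There is thus a local map $A \to V$, with $V$ as in (2), for which $Q\ten_AV$ has finite length. Let $Y_V$ be the base change of $Y$ to $\Spf V$, and $y'$ a point over $y$. The quotient $\hat{\cO}_{Y_V,y'}/(s)$ is a factor of $Q\ten_AV$, so $\dim\hat{\cO}_{Y_V,y'} \le e$.

On the other hand, (2) and the smoothness of the chart imply that every closed point of $Y_V$ lifts to a point over a finite extension of $V$. The $V$-torsion in $\cO(Y_V)$ therefore vanishes at all closed points. The quotient by this torsion is flat over $V$, and its special fibre has the same underlying space as that of $Y_V$. This fibre has dimension $e$ at $y'$, so $\dim\hat{\cO}_{Y_V,y'} \ge e+1$, a contradiction.
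\end{proof}

\begin{remark}
The hypothesis on the diagonal can itself be checked with Theorem \ref{arcs}, by induction on $n$. Formal points then only ever have to be algebraised over discrete valuation rings.
\end{remark}

\subsection{Examples}

\begin{example}
Over $\bF_p$, the functor $F(A):=(\pi_0A)_{\perf}$ is admissible, with zero cotangent complex, and its perfection is $\bA^1_{\perf}$. For a test ring $V$, the map $X(V) \to \hat{X}(V)$ is the projection to the residue field. Thus $F$ satisfies conditions (1) and (3) of Theorem \ref{main}, but not (2).

The formal completion of $\bA^1_{\bF_p}$ at the origin satisfies (1) and (2), but not (3).
\end{example}

\begin{example}
Flat descent cannot be weakened to \'etale descent, as the following variant of an example in \cite{dJ} shows. Let $F \subset \bA^1_{\bF_p}$ consist of the points whose image in $(\pi_0A)_{\red}$ is a $p$th power. This is an \'etale sheaf which preserves filtered colimits, and it is formally \'etale over $\bA^1$. It agrees with $\bA^1$ on perfect rings and on the quotients $V/\pi^j$ of test rings. If it were geometric, then $F \to \bA^1$ would be a surjective \'etale monomorphism, and hence an isomorphism. But the coordinate on $\bA^1$ is not a $p$th power.
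\end{example}

\begin{example}\label{cusp}
In characteristic $0$, the counterpart of perfection is seminormalisation. Let $\Gamma$ be the cusp $b^2=a^3$ over $\Q$. Let $F \subset \Gamma$ consist of the points $(a,b)$ which have the form $(t^2,t^3)$ in $(\pi_0A)_{\red}$.

Such a $t$ is unique, so $\pi^0F$ is an \'etale sheaf. If $t$ exists over a finite locally free cover $A'$ of $A$, lift it to $\tau \in A'$. The trace of $\tau$, divided by the rank, takes the required value at every geometric point, so $t$ exists over $A$. Hence $\pi^0F$ is an fppf sheaf. It preserves filtered colimits, and $F$ is formally \'etale over $\Gamma$, so $F$ is admissible.

Now, $F$ agrees with $\Gamma$ on all seminormal rings, which include valuation rings, and on the quotients $V/\pi^j$. However, it is not geometric, by the argument of the previous example. The analogue of Theorem \ref{main} therefore fails over $\Q$. Since $F$ has geometric diagonal and the normalisation $\bA^1 \to F$ lifts all arcs, this also shows that condition (1) cannot be omitted from Theorem \ref{arcs}.
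\end{example}

\end{document}
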